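\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\done}{\hfill $\Box$\medskip}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title{On the Classification of Monomial Bent and Almost Bent Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime, and suppose that all prime factors of $n$ exceed a constant depending only on $p$. For example, $n$ may be any large prime. We prove that the only weakly regular bent functions $Tr(ax^d)$ over $\F_{p^n}$ are the quadratic ones and the Coulter-Matthews functions. No restriction is placed on $d$. Without weak regularity, we show that every further planar exponent belongs to a list of equivalence classes whose size is bounded independently of $n$. For $p=2$ and such $n$, all but a bounded number of classes of almost bent exponents have the form $(2^i+1)/(2^j+1)$. These results start from a theorem valid for all $p$ and $n$: every planar or almost bent exponent satisfies $Qd\equiv P\pmod{p^n-1}$, where $P$ and $Q\not\equiv0$ are signed sums of a bounded number of powers of $p$.
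\end{abstract}

%===========================================================================
\section{Introduction}

Let $p$ be a prime, $q=p^n$ and $\omega=e^{2\pi i/p}$, and let $Tr$ be the trace from $\F_q$ to $\F_p$. The Walsh coefficients of the monomial function $Tr(ax^d)$ are the sums
$$W(a,b)=\sum_{x\in\F_q}\omega^{Tr(ax^d+bx)},\qquad b\in\F_q.$$
The function is bent if they all have absolute value $\sqrt q$. It is weakly regular if moreover $W(a,b)=W(a,0)\omega^{g(b)}$ for some $g:\F_q\to\F_p$. Up to normalization, $g$ is then its dual. For odd $p$, the map $x^d$ is planar if $(x+1)^d-x^d$ permutes $\F_q$, which happens exactly when $Tr(ax^d)$ is bent for all $a\ne0$. For $p=2$ and odd $n$, the map is almost bent if $W(a,b)\in\{0,\pm\sqrt{2q}\}$ whenever $a\neq0$. Two exponents are equivalent if they differ modulo $q-1$ by a factor $p^i$.

The known planar exponents are the quadratic exponents $p^k+1$ with $n/\gcd(n,k)$ odd, and the Coulter-Matthews exponents $(3^k+1)/2$ with $p=3$ and $\gcd(k,2n)=1$ \cite{CM}. Weak regularity of the second family was conjectured in \cite{HK} and proved in \cite{HHKWX}. Hu, Zhang and Shao \cite{HZS} expressed the dual through Stickelberger's theorem, and Hu, Yang and Tang \cite{HYT} made it explicit for all parameters. The basic question left open is whether any other such monomial exists.

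It is conjectured that the list of planar exponents is complete. This is known for $n\le3$ \cite{Jo,Co,BCV}, for $n=4$ with $p>3$ \cite{CL}, for $n$ a power of two with $p>5$ \cite{BB}, and for $q\le2^{30}$ \cite{BF}. Zieve \cite{Zi} proved it for exponents with $(d-1)^4\le q$. In characteristic two, the Gold, Kasami, Welch and Niho exponents and their inverses are conjectured to be the only almost bent ones, see \cite{Ca}. The case of a fixed exponent was settled in \cite{HM}. Katz and Tiep \cite{KT} classified the fixed rational exponents for which $W$ has finite monodromy. To our knowledge, no earlier result describes arbitrary exponents when $n$ is a large prime.

We call $n>1$ {\em $C$-rough} if all its prime factors exceed $C$. The $C$-rough integers have positive density and include all large primes. We prove that for each $p$ there is a constant $C$ with the following properties.

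1) For every $n$, a planar or almost bent exponent satisfies $Qd\equiv P\pmod{q-1}$, where $P$ and $Q\not\equiv0$ are sums of at most $C$ terms $\pm p^i$ (Theorem \ref{thm_rel}). Writing known exponents as fractions was advocated in \cite{KOPS}; here such a form is forced.

2) For $p=2$ and $C$-rough $n$, all but a bounded number of classes of almost bent exponents have the form $(2^i+1)/(2^j+1)$ (Theorem \ref{thm_ab}).

3) For odd $p$ and $C$-rough $n$, the weakly regular monomial bent functions are exactly the quadratic and the Coulter-Matthews functions. There are at most boundedly many further classes of planar exponents (Theorem \ref{thm_main}).

We do not exclude these further classes, which would not be weakly regular. So the conjecture on planar monomials is not completely settled in these degrees.

Section \ref{sec_pre} collects notation and tools. Section \ref{sec_rel} proves the relation $Qd\equiv P$ by a probabilistic argument. In Section \ref{sec_lim} this relation attaches a limit $P/Q$ in characteristic zero to a sequence of exponents. Section \ref{sec_tr} determines the transcendental limits, Section \ref{sec_rec} recovers the exponent from its limit, and Section \ref{sec_alg} treats the algebraic limits. Open questions are listed in Section \ref{sec_con}.

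%===========================================================================
\section{Preliminaries}\label{sec_pre}

\subsection{Weights Modulo $p^n-1$}

The prime $p$ is fixed throughout. Put $\nu=(p-1)n/2$ and $e(\theta)=e^{2\pi i\theta}$, and let $\{\theta\}$ be the fractional part. For $a\in\Z_{q-1}$ and $i$ modulo $n$, let $\theta_i(a)=p^ia/(q-1)\in\R/\Z$. The sum of the base-$p$ digits of $a$ is
$$\wt(a)=(p-1)\sum_i\{\theta_i(a)\}.$$
It is subadditive. A nonempty sum of fewer than $2\nu$ powers of $p$ is nonzero in $\Z_{q-1}$. Let $\|a\|$ be the least number of terms $\pm p^i$ with sum $a$. This norm is subadditive and submultiplicative, and $\|a\|\le pn$.

\begin{lemma}\label{lem_norm}
With constants depending only on $p$,
$$\|a\|\ll\sum_i|e(\theta_i(a))-1|^2\qquad\mbox{and}\qquad\sum_i|e(\theta_i(a))-1|\ll\|a\|.$$
A nonzero $a$ has $O(1)$ representations $\pm p^l\pm p^{l'}$.
\end{lemma}
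\pf Represent $\theta_i(a)$ by $t_i\in(-\frac12,\frac12]$. The numbers $a_i=pt_i-t_{i+1}$ are integers, and $a=\sum_{i=0}^{n-1}a_ip^{n-1-i}$. Hence $\|a\|\le\sum a_i^2\ll\sum t_i^2$. The second bound holds for $a=\pm p^l$, and its left side is subadditive.

If $a\ne0$, then $|t_i|\ge1/(p+1)$ for some $i$. So one of $\theta_i(p^l)$, $\theta_i(p^{l'})$ is at distance at least $1/(2p+2)$ from $0$. This leaves $O(1)$ choices for that term, and it determines the other. \done

The exponents studied below satisfy
\begin{equation}\label{V}
\wt(z)+\wt(-dz)\ge\nu\quad\mbox{for all nonzero }z\in\Z_{q-1}.
\end{equation}

\subsection{Gauss Sums and Monomial Bent Functions}

Let $\chi$ be the Teichm\"uller character for a prime ideal $\mathcal{Q}$ above $p$, and let $G(\cdot)$ denote Gauss sums. For $a\ne0$ we have the expansion used in \cite{HZS},
\begin{equation}\label{mellin}
(q-1)W(a,1)=q+\sum_{z=1}^{q-2}G(\chi^{-z})G(\chi^{dz})\chi^z(a).
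\end{equation}
By Stickelberger's theorem, the coefficient of $\chi^z(a)$ has $\mathcal{Q}$-adic valuation $\wt(z)+\wt(-dz)$. By orthogonality, (\ref{V}) holds whenever all $W(a,1)$ are divisible by $\sqrt q$. In particular it holds for planar and almost bent exponents, as is well known \cite{BB,CCD}.

\begin{lemma}\label{lem_bent}
Let $p$ and $n$ be odd, let $h=(q-1)/2$, and suppose that $Tr(a_0x^d)$ is bent for some $a_0$.

1) We have $\gcd(d,q-1)=2$, the map $x^d$ is planar, and $d\equiv2\pmod{p-1}$.

2) If $y\ne0,h$ and all digits of $y$ are at most $(p-1)/2$, then $\wt(dy)\ge\wt(y)$. The inequality is strict if $\wt(y)=p-1$.

3) If $Tr(a_0x^d)$ is weakly regular and $A+B=2$ in $\F_q$, then $2(A^d+B^d-2)$ is a square.
\end{lemma}
\pf Let $\eta$ be the quadratic character and $G=G(\eta)$. A Walsh coefficient of a bent function, divided by $G$, is an integer of $\Q(\omega)$ whose conjugates all have modulus one. It is therefore $\pm\omega^j$.

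1) Put $\delta=\gcd(d,q-1)$. Then $W(a_0,0)^p=\pm G^p$ is congruent to $1$ modulo $\delta$. As $n$ is odd, $-G$ is a conjugate of $G$, so $\delta\mid2$. Since $W(a_0,0)\ne0$, we get $\delta=2$. Every $a\ne0$ now has the form $a_0cx^d$ with $c\in\F_p^*$. Substitution and conjugation carry bentness and weak regularity from $a_0$ to $a$. Thus $x^d$ is planar on $\F_q$, hence on $\F_p$, and $d\equiv2\pmod{p-1}$ by \cite{Jo}.

2) The inequality is (\ref{V}) for $z=h-y$. Let $Z$ be the set of $z\ne0,h$ with equality in (\ref{V}). Dividing (\ref{mellin}) by $G$ and reducing modulo $\mathcal{Q}$ shows that $a^h+\psi(a)=\pm1$ for $a\ne0$, where $\psi(a)=\sum_{z\in Z}c_za^z$ with all $c_z\ne0$. Hence $\psi^2=-2a^h\psi$ on $\F_q$.

For $z\in Z$, reducing the equality modulo $p-1$ gives $-z\equiv h$. So $\wt(-dz)$ is a positive multiple of $p-1$, and $\wt(z)\le\nu-(p-1)$. Thus $\psi^2$ has algebraic degree at most $2\nu-2(p-1)$. If $h-y\in Z$, then $a^h\psi$ contains a monomial of degree $\wt(-y)=2\nu-\wt(y)$. This forces $\wt(y)\ge2(p-1)$.

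3) For $a\ne0$ we have $W(a,b)=\eta(a)G\omega^j$, and by conjugation $W(2a,2b)=\eta(2a)G\omega^{2j}$. Hence
$$W(a,b)^2=W(2a,2b)\sum_{s\in\F_q}\omega^{Tr(2as^2)},$$
which also holds for $a=0$. By Fourier inversion, the multisets $\{(A^d+B^d,A+B)\}_{A,B}$ and $\{(2x^d+2s^2,2x)\}_{x,s}$ coincide. \done

\subsection{Some Known Results}

We shall quote the following results.

(R1) \cite{Va} For each $N\ge1$ there is a real trigonometric polynomial $\phi(\theta)\ge\{\theta\}-\frac12$ of degree at most $N$ with mean $1/(2N+2)$. Consequently $\widehat\phi(b)=i/(2\pi b)+O(1/N)$ for $b\ne0$.

(R2) \cite{Da} Let $((\theta))=\{\theta\}-\frac12$ for $\theta\notin\Z$, and $((\theta))=0$ otherwise. With $\mu$ the M\"obius function, $\sum_{j\ge1}\mu(j)((j\theta))/j=-\sin(2\pi\theta)/\pi$ for all $\theta$.

(R3) \cite[Th\'eor\`eme 1]{Ch} Let $E$ be a finitely generated multiplicative group in a number field, and let $k,b\ge1$. There is an integer $M$ prime to $b$ such that every element of $E$ congruent to $1$ modulo $M$ is a $k$-th power in $E$.

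(R4) (Hrushovski; see \cite[Theorem 0.1]{Var}) Let $X$ be a geometrically irreducible variety over $\F_p$ and $f:X\to X$ a dominant morphism. For all large $k$ there is $v\in X(\overline\F_p)$ with $f(v)=\mathrm{Frob}^k(v)$, where $\mathrm{Frob}$ is the $p$-th power map.

(R5) \cite{Zi} If $x^d$ is planar on $\F_q$, $p\nmid d$ and $(d-1)^4\le q$, then $d=p^k+1$, or $p=3$ and $d=(3^k+1)/2$.

%===========================================================================
\section{A Universal Relation}\label{sec_rel}

In this section $n$ is arbitrary and $d$ satisfies (\ref{V}). Implied constants depend only on $p$. Fix a large even integer $k\ge100$, also depending only on $p$. Among the nonzero $Q\in\Z_{q-1}$ with $\|Q\|\le k$, choose one for which $N=\|Qd\|$ is least. We assume that $N$ is large in terms of $k$, so that $n$ is large too, and derive a contradiction.

The plan is to take a sparse random $z$ and modify it, favouring the modifications that lower $\wt(-dz)$. Improving a random assignment along its gradient is familiar from constraint satisfaction \cite{Bar}.

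Call $a\in\Z_{q-1}$ {\em resonant} if $\|ad\|<N^{19/20}$.

\begin{lemma}\label{lem_res}
1) If $a$ is a sum of at most four resonant elements and $\|a\|\le k$, then $a=0$.

2) No integer $b$ with $0<|b|\le2N$ is a sum of at most two resonant elements.

3) Let $\mathcal B$ be the set of integers $b$ with $0<|b|\le N$, not of the form $\pm p^s$, for which some $b\pm p^l$ is resonant. Then $\sum_{b\in\mathcal B}1/|b|\ll k^{-1/2}$.
\end{lemma}
\pf Part 1) follows from the minimality of $N$.

For 2), let $J=\lceil N^{1/30}\rceil$. Since $\binom{J}{k/2}>2N$, two different sums of $k/2$ distinct powers $p^j$ with $j<J$ are congruent modulo $b$. Their difference $bc$ is nonzero in $\Z_{q-1}$, with $\|bc\|\le k$ and $\|c\|\le pJ$. Thus $\|bd\|\ge N/(pJ)>2N^{19/20}$.

For $b\in\mathcal B$ choose $s_b=\pm p^l$ with $b+s_b$ resonant. As $|b|\le pn$ and $|b|$ is not a power of $p$, we have $b+s_b\ne0$. So $|b|\ge k$ by 1). If $b_1-b_2=b_3-b_4\ne0$ in $\mathcal B$, then $s_{b_1}-s_{b_2}=s_{b_3}-s_{b_4}$ by 1). By 2), the map $b\mapsto s_b$ is injective. Lemma \ref{lem_norm} now shows that each nonzero difference occurs $O(1)$ times in $\mathcal B$. Hence $\mathcal B$ has $O(\sqrt X)$ elements in $[-X,X]$, and 3) follows. \done

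Put $\lambda=N^{-9/10}$ and $\mu=N^{-4/3}$. Write $Q=Q_+-Q_-$, where $Q_\pm$ are sums of at most $k$ powers of $p$. For $i$ modulo $n$, let $\xi_i,\alpha_i\in\{0,1\}$ be independent random variables with means $\lambda$ and $\mu$. Put
$$z_0=\sum_i(\xi_i+\alpha_iQ_-)p^i,\qquad y=-dz_0.$$
Write $e_a=e(ay/(q-1))$, and let $\E'$ be the expectation for fixed $(\alpha_i)$. If $a$ is not resonant, Lemma \ref{lem_norm} gives
\begin{equation}\label{negl}
|\E'e_a|=\prod_i|1-\lambda+\lambda e(\theta_i(ad))|\le\exp(-cN^{1/20})
\end{equation}
for some $c>0$. Such terms are negligible in all estimates below.

Take $\phi$ from (R1), and put $\kappa=\sum_{s\ge0}\widehat\phi(p^s)$, so that $|\kappa|\asymp1$. Let $u_{b,t}=e(\theta_t(-bQd))-1$. By Lemma \ref{lem_norm},
\begin{equation}\label{usum}
\sum_t|u_{1,t}|^2\asymp\sum_t|u_{1,t}|\asymp N,\qquad\sum_t|u_{b,t}|\ll N\log N\quad(|b|\le N).
\end{equation}
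Define
$$g_i=-N^{-1/2}\sum_l\mathrm{Re}(\kappa u_{1,i+l}e_{p^l}),\qquad\widetilde\pi_i=\tfrac12+N^{-1/30}g_i,$$
and let $\pi_i$ be the point of $[0,1]$ nearest to $\widetilde\pi_i$.

\begin{lemma}\label{lem_trunc}
We have $\E'\widetilde\pi_i^2\ll1$ and $\E'|\pi_i-\widetilde\pi_i|^2\ll N^{-2}$.
\end{lemma}
\pf It suffices to show $\E'g_i^{60}\ll1$. This power involves only $e_a$ with $\|a\|\le60$. By Lemma \ref{lem_res} and (\ref{negl}), we may replace $y$ by a uniform element of $\Z_{q-1}$. At the cost of a factor two, we may then take its digits to be independent and uniform.

Now $g_i$ has mean $O(1)$. Changing digit $t$ changes it by at most $D_t\ll N^{-1/2}\sum_l|u_{1,i+l}|\,|e(\theta_{l+t}(1))-1|$. Young's convolution inequality gives $\sum_tD_t^2\ll1$, and the bounded differences inequality bounds the moment. \done

\begin{theorem}\label{thm_rel}
For each prime $p$ there is a constant $C$ with the following property. For every $n$ and every $d$ satisfying (\ref{V}), there are $P,Q\in\Z_{q-1}$ with $Q\ne0$, $\|P\|,\|Q\|\le C$ and $Qd=P$.
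\end{theorem}
\pf We must show that $N$ is bounded. Given $(\xi_i)$ and $(\alpha_i)$, choose independent $\epsilon_i\in\{0,1\}$ with means $\alpha_i\pi_i$, and put $z=z_0+Q\sum_i\epsilon_ip^i$. This replaces some terms $Q_-p^i$ by $Q_+p^i$, so $\E\,\wt(z)\le2\lambda n$. By (\ref{V}), and since $\phi(0)\ge0$,
\begin{equation}\label{lower}
\E\sum_j\phi(\theta_j(-dz))\ge-2nN^{-9/10}.
\end{equation}
The left side equals
$$\sum_j\sum_{|b|\le N}\widehat\phi(b)\,\E\Big[e_{bp^j}\prod_i(1+\alpha_i\pi_iu_{b,i+j})\Big].$$
The terms with $b=0$ give $O(n/N)$. For $b\neq0$ we have $\widehat\phi(b)\ll1/|b|$, and we expand the product by degree.

1) The term of degree zero is negligible, because $bp^j$ is not resonant.

2) Every factor of the product has modulus at most one. So the remainder after degree two is at most $\sum\alpha_i\alpha_{i'}\alpha_{i''}|u_{b,i+j}u_{b,i'+j}u_{b,i''+j}|$, summed over $i<i'<i''$. By (\ref{usum}), the total contribution is $O(n\mu^3N^3\log^4N)=O(nN^{-1}\log^4N)$.

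3) Consider degree two. By Lemma \ref{lem_res}, there is at most one $v$ with $\|v\|\le2$ for which $bp^j+v$ is resonant, and $v\ne0$. Lemma \ref{lem_norm} gives $\E'[e_{bp^j}g_i]\ll N^{-1/2}$ and $\E'[e_{bp^j}g_ig_{i'}]\ll N^{-1}$. With Lemma \ref{lem_trunc} we get $\E'[e_{bp^j}\pi_i\pi_{i'}]\ll N^{-1/2}$. The total contribution is $O(n\mu^2N^{3/2}\log^3N)=O(n/N)$.

4) In degree one, replacing $\pi_i$ by $\widetilde\pi_i$ costs $O(n\mu\log^2N)$, and the constant $\frac12$ gives negligible terms. What remains is $N^{-1/30}\E\sum_i\alpha_iS_i$, where
$$S_i=\sum_j\sum_{b\ne0}\widehat\phi(b)u_{b,i+j}\E'[e_{bp^j}g_i].$$
Since $u_{p^s,t}=u_{1,t+s}$, the terms with $b=\pm p^s$ add up to $-|\kappa|^2N^{-1/2}\sum_t|u_{1,t}|^2$, apart from negligible terms. Among the other $b$, only those in $\mathcal B$ matter. For each of them, the condition that $bp^j\pm p^l$ is resonant determines the sign and $l-j$. By (\ref{usum}) and Lemma \ref{lem_res}, they contribute $O(k^{-1/2}N^{1/2})$. For large $k$ we conclude that $S_i\le-cN^{1/2}$ with $c>0$.

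Altogether, the left side of (\ref{lower}) is at most $-cnN^{-13/15}+O(nN^{-1}\log^4N)$. Since $13/15<9/10$, this is impossible for large $N$. \done

%===========================================================================
\section{The Limit of a Sequence of Exponents}\label{sec_lim}

From now on we consider a sequence of pairs $(n,d)$ in which the least prime factor of $n$ tends to infinity, $\gcd(d,q-1)\le2$, and (\ref{V}) holds. Fix a nonprincipal ultrafilter on the index set. Limits, bounds and equalities are understood along it.

In the ultraproduct of the rings $\Z_{q-1}$, let $\Gamma$ be the group of sequences of powers of $p$, and let $\cR$ be the subring of elements of bounded norm. The group $\Gamma$ is torsion-free and divisible, so it contains $p^{\Q}$. Every element of $\cR$ is a finite sum $\sum b_\gamma\gamma$, with nonzero integers $b_\gamma$ and with the $\gamma$ in distinct cosets of $p^{\Z}$. A nonempty sum of this kind is nonzero, because its product with $(p^j\gamma)^{-1}$, divided by $q-1$, tends to $b_\gamma/p^j$ modulo $1$. We call the element {\em nonnegative} if no $b_\gamma$ is negative. Its weight is then bounded.

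It follows that $\cR$ is a domain. It is the union of Laurent polynomial rings
$$\cO[T_1^{\pm1},\ldots,T_r^{\pm1}],\qquad\cO=\Z[U^{\pm1}],\quad U=p^{1/m},$$
where $m\ge1$ and $T_1,\ldots,T_r\in\Gamma$ are independent modulo $p^{\Q}$. We regard $K=\Q(U)$ as a subfield of $\R$ with $U>0$, and we enlarge $m$ when needed.

By Theorem \ref{thm_rel}, $Qd=P$ with $P,Q\in\cR$ and $Q\ne0$. Also $P\ne0$, since otherwise $2Q=0$. The fraction $d_0=P/Q$ does not depend on the relation chosen, and we call it the {\em limit} of $d$.

\begin{lemma}\label{lem_gcd}
If an element $w$ of the ultraproduct is annihilated by a nonzero $Q\in\cR$, then its additive order is $q^{o(1)}$.
\end{lemma}
\pf Write $Q=\sum_{j=1}^k\pm p^{k_j}$ and fix $\epsilon>0$. Dirichlet's theorem gives a bounded $m$ with $mk_j\equiv e_j\pmod n$ and $|e_j|\le\epsilon n$. Up to a unit, $Q=g(p^{1/m})$, where $g\in\Z[X]$ has degree at most $2\epsilon n$ and is a sum of $k$ signed monomials. The irreducible polynomial $X^m-p$ does not divide $g$. Their resultant is therefore nonzero. It is at most $k^mp^{2\epsilon n}$ in absolute value, and it annihilates $w$. \done

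Next we transfer (\ref{V}) to the limit. Let $\Omega$ be the torsion subgroup of the $\cO$-module $\mathrm{Hom}(\cO,\R/\Z)$. For $\xi\in\Omega$ the sequence $\xi(U^i)$ is periodic. Let $V^+(\xi)$ be the mean of $\{\xi(U^i)\}$, and let $V^-(\xi)=1-V^+(-\xi)$. Thus $V^-$ is the same mean with each zero counted as $1$. We write sequences as series $\sum_t\xi_tT^t$, so that Laurent polynomials in $T$ act on them.

\begin{definition}
A nonzero $f\in K(T)$ is {\em admissible} if the following holds whenever $f=P/Q$ with $P,Q\in\cO[T^{\pm1}]$, for any $m$. Let $\xi$ be a sequence in $\Omega$ and $\rho$ a real sequence. Put $(x,z)=(-P\xi,Q\xi)$ and $(x',z')=(-P\rho,Q\rho)$, and suppose that $x'_tz'_t\ne0$ for $1\le t\le R$. Then
\begin{equation}\label{test}
\sum_{t=1}^R\left(V^{\sgn\,x'_t}(x_t)+V^{\sgn\,z'_t}(z_t)\right)\ge R/2-O(1),
\end{equation}
with a constant independent of $\xi$, $\rho$ and $R$.
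\end{definition}

A nonzero Laurent polynomial acts surjectively on both kinds of sequences. Hence, for each $m$, it is enough to check one representation of $f$. Admissibility is preserved by $f\mapsto1/f$, by multiplication by $T$, and by replacing $T$ with $\varrho T$ for $\varrho\in p^{\Q}$.

\begin{proposition}\label{prop_test}
Let $Qd=P$ with $P,Q\in\cO[T_1^{\pm1},\ldots,T_r^{\pm1}]$. If $P(T,1,\ldots,1)$ and $Q(T,1,\ldots,1)$ are nonzero, then their quotient is admissible.
\end{proposition}
\pf Fix $\xi,\rho,R$, then a large $L_0$, and then a much larger $L$. On the box of elements
$$\gamma=U^iT_1^{-t}T_2^{t_2}\cdots T_r^{t_r},\qquad0\le i<m(L+L_0),\quad1\le t,t_2,\ldots,t_r\le R,$$
put $\vartheta(\gamma)=\xi_t(U^i)+p^{i/m-L}\rho_t\in\R/\Z$. Note that $\vartheta(p\gamma)=p\vartheta(\gamma)$.

The group of powers of $p$ in $\Z_{q-1}$ is a quotient of $\langle U,T_1,\ldots,T_r\rangle\cong\Z^{r+1}$ by a lattice whose shortest vector tends to infinity. Cutting a Voronoi cell by a grid, we cover all but $o(n)$ of its elements by disjoint translates of the box. The digits of $y\in\Z_{q-1}$ are the leading digits of the numbers $\{p^jy/(q-1)\}$. We may therefore choose $y$ so that, on each translate, $\{\gamma_0\gamma y/(q-1)\}$ has the same leading digit as $\{\vartheta(\gamma)\}$. These two points of $\R/\Z$ then differ by $O(p^{i/m-L-L_0})$.

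Suppose that $L_0\le i\le m(L-L_0)$ and that $t,t_2,\ldots,t_r$ are not within $O(1)$ of $1$ or $R$. Then $\gamma_0\gamma Qy/(q-1)$ equals $z_t(U^i)$ plus a small real number with the sign of $z'_t$. The same holds for $-Py$ with $x_t$ and $x'_t$. Apply (\ref{V}) to the nonzero element $Qy$, bounding the fractional parts at all other positions by $1$. Letting $n$, and then $L$, tend to infinity gives (\ref{test}). \done

%===========================================================================
\section{The Case of a Transcendental Limit}\label{sec_tr}

Let $f=P/Q$ be admissible, where $P,Q\in\cO[T]$ are coprime in $K[T]$, have nonzero constant terms, and $\deg P>0$. Let $\mathcal K$ be the space of real sequences $\beta$ with $P\beta=0$.

Every real solution of $Qx+Pz=0$ has the form $(-P\rho,Q\rho)$. There is one with all $x_t>0$, and adding a small multiple of it makes zero entries of $x$ positive on $[1,R]$. So (\ref{test}) with $\xi=0$ shows that every real solution with all $z_t\neq0$ satisfies
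\begin{equation}\label{real}
\#\{1\le t\le R:x_t<0\}+\#\{1\le t\le R:z_t<0\}\ge R/2-O(1).
\end{equation}

\begin{lemma}\label{lem_roots}
After replacing $T$ by $\varrho T$ for some $\varrho\in p^{\Q}$, the polynomial $P$ divides $1+T^a$ for some $a\ge1$.
\end{lemma}
\pf Let $\zeta_1,\ldots,\zeta_s$ be the distinct complex roots of $P$. Let $A$ and $H$ be the images of $\cO[T^{\pm1}]$ and $\langle U,T\rangle$ in $\mathbb C^s$ under evaluation at these roots. We claim that $-1\in H$.

Suppose not, and let $E=\langle-1,U,\zeta_1,\ldots,\zeta_s\rangle$. For some $k$, the element $-1$ is not a $k$-th power in the finitely generated group $E^s/H$. By (R3), there is an integer $M$ such that the image $\overline H$ of $H$ in the finite ring $A/MA$ does not contain $-1$, and such that $Q$ is invertible in this ring.

For each homomorphism $\psi:A/MA\to\R/\Z$, we can then use $x=0$ and $z_t(U^i)=\psi(U^iT^{-t})$ in (\ref{test}). Take $x'>0$ and $z'$ close to $\pm\beta$, where $\beta\in\mathcal K$ has no zero entry, and average over the two signs. This gives $\sum_{g\in\overline H}((\psi(g)))\ge0$. Replacing $\psi$ by $-\psi$, we get equality for all $\psi$. By (R2), $\sum_{g\in\overline H}\sin2\pi\psi(g)=0$ for all $\psi$. Hence $\overline H=-\overline H$, a contradiction.

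So some $U^iT^a$ equals $-1$ at all roots, and we may take $a>0$. After rescaling $T$, all roots satisfy $\zeta_j^a=-1$. Suppose that one of them is a multiple root. For a large odd $M$, choose an $M$-th root of unity $\zeta$ within $\pi/M$ of it. Put
$$z_t=\pm\mathrm{Re}\,\zeta^{-t},\qquad x_t=\mp\mathrm{Re}\left(\zeta^{-t}P(\zeta)/Q(\zeta)\right).$$
Then $|z_t|\gg1/M$ and $x_t=O(M^{-2})$. For one choice of sign, fewer than half of the $z_t$ in a period are negative. As $P(1)\ne0$, adding a constant solution of size $O(M^{-2})$ makes $x$ positive and preserves the signs of $z$. This contradicts (\ref{real}). \done

We take $a$ least and call it the {\em length} of $P$. Then $T^j$ is congruent to a real constant modulo $P$ only if $a\mid j$. So the functionals $\beta_t$ and $\beta_{t'}$ on $\mathcal K$ are independent unless $t\equiv t'\pmod a$. Put
$$F=Q(1+T^a)/P=\sum_jF_jT^j.$$

\begin{lemma}\label{lem_cross}
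The remainder of $F$ modulo $1+T^a$ has at most two terms. If $\deg F<2a$, then $F$ has no negative coefficient.
\end{lemma}
\pf For $0\le c<a$ and $i\ge-1$, put $s_{c,i}=\sum_{j=0}^i(-1)^jF_{c+ja}$, and let $A_c$ be its eventual value. The remainder is $\sum_cA_cT^c$. For a real $b$ different from all $s_{c,i}$, let $n_c(b)$ be the sum of $\sgn\,F_{c+ia}$ over those $i$ for which $b$ lies between $s_{c,i-1}$ and $s_{c,i}$. This number is odd if $b$ lies between $0$ and $A_c$.

Real solutions satisfy $z_t+z_{t-a}=-(Fx)_t$. Hence (\ref{real}) can be written
\begin{equation}\label{cross}
2\,\#\{t:x_t<0\}+\sum_{t:\,z_tz_{t-a}>0}\sgn\,(Fx)_t\ge-O(1).
\end{equation}
If $x$ is the series $1$ and $\beta\in\mathcal K$, then $z_{c+ia}=(-1)^i(\beta_c-s_{c,i})$ is a solution which agrees with $\beta$ for $t<0$. For large $t$ it agrees with $\beta-A$, where $A\in\mathcal K$ extends $(A_c)$. More generally, an isolated entry $x_{t_0}=v$ with $a\mid t_0$ changes the current value $\beta_{t_0+c}$ to $\beta_{t_0+c}-vA_c$. In the class $c$ modulo $a$, it contributes $\sgn(v)\,n_c(\beta_{t_0+c}/v)$ to the sum in (\ref{cross}).

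Fix $c$ and $b$. Place isolated positive entries one after another, at bounded distances. Choose the parity of $t_0/a$ and the size of $v$ so that $\beta_{t_0+c}/v=b$ each time. Then add to $z$ a very large element of $\mathcal K$ which vanishes exactly on the class $c$. The other classes now contribute nothing, so (\ref{cross}) gives $n_c(b)\ge0$.

Next take $\beta$ generic and close to $-A/2$, and put entries $v=-1$ at the multiples of a large odd multiple of $a$. Each of them contributes at most $2-\#\{c:A_c\ne0\}$ to (\ref{cross}). This proves the first assertion.

If $\deg F<2a$, each class has at most two terms. When they have opposite signs, the two intervals in the definition of $n_c$ are disjoint. So a negative coefficient would give $n_c(b)<0$ for some $b$. \done

Since $(1+T^a)/P=\gcd(F,1+T^a)$, Lemma \ref{lem_cross} shows that this quotient is a constant times $1$ or $1+T^e$, where $a/e\ge3$ is odd. In the first case $P$ is a {\em binomial}. In the second case we call it {\em alternating}, as its coefficients alternate in sign. The same applies to $Q$, with its own rescaling of $T$, if $Q$ is not constant. Let $b$ be the length of $Q$, with $b=0$ for constant $Q$.

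\begin{lemma}\label{lem_two}
If $a\ge b$, then either $F=\kappa_1$, or $F=\kappa_1+\kappa_2T^j$ with $0<j<a$, or $P$ is a binomial and $F=\kappa_1(1+\varrho T^a)$ with $\varrho\in p^{\Q}$.
\end{lemma}
\pf First we show, without assuming $a\ge b$, that $P$ cannot be alternating while $Q$ is a binomial. If $a-e<2b$, this would contradict the second assertion of Lemma \ref{lem_cross} for $1/f$. Otherwise $F$ is a multiple of $(1+T^e)(1+\varrho T^b)$, which has degree less than $a$ and at least three terms. This contradicts the first assertion. By symmetry, the reverse combination is also impossible.

The lemma is clear if $Q$ is constant or if both are binomials. If both are alternating, then
$$F=\kappa_1(1+T^e)\sum_{i=0}^{k-1}(-\varrho T^{e'})^i,\qquad b=ke',\quad k\ge3\mbox{ odd}.$$
This has degree less than $2a$, so no coefficient is negative. The coefficient of $T^{e'}$ forces $e=e'$ and $\varrho\le1$, and that of $T^{2e'}$ forces $\varrho\ge1$. Thus $F=\kappa_1(1+T^b)$, and $b<a$ by coprimality. \done

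\begin{lemma}\label{lem_coef}
If $a\ge b$, then $F$ is a sum of one or two elements of $p^{\Q}T^{\Z}$.
\end{lemma}
\pf Put $\kappa_2=0$ in the first case of Lemma \ref{lem_two}, and $\kappa_2=\varrho\kappa_1$ in the third, where we may assume $\varrho\in\langle U\rangle$. If $(X,Z)$ solves $QX+PZ=0$ over $K$ with bounded denominators, then by coprimality there is an integer $c\ge1$ such that $(cX\xi,cZ\xi)$ can be used in (\ref{test}) for every $\xi\in\Omega$.

In the first two cases, take $X=(1+T^a)\sum_iT^{iD}$ and $Z=-F\sum_iT^{iD}$, with $D$ a large multiple of $2a$. Take $x'>0$ and $z'$ close to some $\beta\in\mathcal K$ which has no zero entry and is negative on the support of $F$. Exactly half of the entries of $\beta$ are negative.

In the third case take, in each class modulo $a$, the solution
$$X_{2i}=0,\quad X_{2i+1}=\varrho^i,\quad Z_{2i}=-\kappa_1\varrho^i,\quad Z_{2i+1}=0.$$
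For $(x',z')$, add to it a small real solution which is positive at all these zero entries. Such a solution is found by solving the recurrence step by step.

In each case (\ref{test}) becomes
$$V^+(c\kappa_1\xi)+V^+(c\kappa_2\xi)\le2V^+(c\xi).$$
In particular $c\xi=0$ implies $c\kappa_i\xi=0$. By duality $\kappa_i\in\cO$, and we may drop $c$. For a large $L$ prime to $m$, map $\cO$ to $\Z_{p^L-1}$ by sending $U$ to the power of $p$ whose $m$-th power is $p$. Let $\xi$ be this map divided by $p^L-1$. The inequality says that the images of $\kappa_1$ and $\kappa_2$ have total weight at most two. As $L$ grows, the positions of $1,U,\ldots,U^{m-1}$ move apart. So the coordinates of $\kappa_1,\kappa_2$ in this basis are nonnegative, and their digits add up to at most two. \done

\begin{proposition}\label{prop_tr}
After multiplying $d$ by an element of $\Gamma$, either $d_0\in K$ for some $m$, or
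\begin{equation}\label{binom}
d_0=P/Q\quad\mbox{with}\quad P\in\{1,1+T\},\quad Q\in\{1,1+T'\},\quad T,T'\in\Gamma.
\end{equation}
\end{proposition}
\pf Let $Qd=P$ in $\cO[T_1^{\pm1},\ldots,T_r^{\pm1}]$, and suppose that $d_0\notin K^*\Gamma$. Let $S\subset\Z^r$ be the union of the supports of $P$ and $Q$. Change the basis of $\Z^r$ so that the first coordinate is injective on all sums of at most twenty elements of $\pm S$. Let $\overline P,\overline Q$ be the specializations in Proposition \ref{prop_test}. Their quotient is not a constant times a power of $T$. Lemma \ref{lem_coef}, applied to it or to its inverse, gives $\overline PB'=\overline QB$, where $B,B'$ are sums of one or two elements of $p^{\Q}T^{\Z}$.

This identity involves at most four translates of $\overline P$ and $\overline Q$. Join two of them if their supports meet. The resulting graph is connected, because no one or two of them cancel by themselves. So, up to a common shift, the exponents in $B$ and $B'$ are first coordinates of sums of at most six elements of $\pm S$. Lift them accordingly. By injectivity the identity lifts too, and (\ref{binom}) follows. \done

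%===========================================================================
\section{Recovering the Exponent from Its Limit}\label{sec_rec}

The fraction $P/Q$ in Proposition \ref{prop_tr} may arise by cancelling a common factor. So we know only that $Qd-P$ is annihilated by a nonzero element of $\cR$. We now bound its order. The next lemma is stated so that it applies both to $d$ and to its inverse.

\begin{lemma}\label{lem_move}
Let $\delta\in\{1,2\}$, and let $v$ satisfy $\wt(\delta j)+\wt(-vj)\ge\nu$ for all $j\ne0$. Let $P,Q\in\cR$ be nonzero. Suppose that $w=Qv-P$ is annihilated by a nonzero element of $\cR$ and has order $N\to\infty$. Assume that either

(a) $Q$ is a positive integer and $P,r\in\cO$; or

(b) $Q=1+T'$ with $T'\in\Gamma$, $P/Q\notin\cR\otimes\Q$, and $r\in\cR$.

\noindent If $Qr$ is nonnegative, then so is $Pr$. If $P,Q,r$ are positive integers, then $\wt(Pr)\le\wt(\delta Qr)$.
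\end{lemma}
\pf 1) {\em A random element.} Let $a=b_1+b_2\gamma$, where the integers $b_1,b_2$ are not both zero and $\gamma\in\Gamma\setminus p^{\Z}$. In case (a) take $\gamma\in\langle U\rangle$. We claim that $av\in\cR$ implies $b_1b_2<0$.

Indeed $aw=Qav-aP$ then lies in the domain $\cR$, so $aw=0$. Since $N\to\infty$, the element $a$ divides no nonzero integer. This excludes case (a), and it excludes $b_1b_2=0$. In case (b), $Q$ divides $aP$, so $a$ and $1+T'$ have a common factor in a Laurent polynomial ring over $K$. Their Newton segments are then parallel, so a nonzero power of $\gamma$ lies in $\langle p,T'\rangle$. Evaluation at a common complex zero gives $b_1/b_2=\pm p^i$. The plus sign is impossible, since $\gcd(1+p^l,q-1)\le2$ for odd $n$.

Let $j_0=\sum\xi_ip^i$, with independent $\xi_i\in\{0,1\}$ of mean $\lambda$, and put $x=-vj_0$. Let $\lambda\to0$ slowly enough. As in (\ref{negl}), for each of the countably many $a$ needed below, $\E\,e(ax/(q-1))$ tends to $1$ if $av\in\cR$ and to $0$ otherwise.

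Thus each $\theta(\gamma)=\gamma x/(q-1)$ is asymptotically uniform, and $\E(\wt(\delta j_0)+\wt(x))=\nu+o(n)$. For $\gamma,\gamma'$ in different cosets of $p^{\Z}$, there are two possibilities. Either $\theta(\gamma)$ and $\theta(\gamma')$ are asymptotically independent, or $b\theta(\gamma)-b'\theta(\gamma')\to0$ in probability for some positive integers $b,b'$.

2) {\em Local improvements are rare.} Fix a set $I$ of digit positions of bounded size. Call a position $i$ {\em good} if the expansion of $x$ contains a part $D_i$, supported in $i+I$, with
$$\wt(D_i-p^iPr)+\wt(\delta Qr)<\wt(D_i).$$
The probability of this event does not depend on $i$. We claim that it tends to $0$.

Suppose not. With probability $1-o(1)$, we can assign to the terms $\pm p^k$ of $P$ distinct positions $k'$ at which $x$ has a nonzero digit, with $0\le k'-k-\log_pN\le\sqrt n$. Choose greedily a set $J$ of good positions such that the sets $i+I$ are disjoint and avoid all $k'$. Then $\E|J|\gg n$. Put $s=r\sum_{i\in J}p^i$, choose $0\le t<N$ with $w(s+t)=0$, and let $j=j_0+Q(s+t)$. We have
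$$-vj=\Big(x-\sum_{i\in J}D_i-\sum p^{k'}\Big)+\sum_{i\in J}(D_i-p^iPr)+\sum(p^{k'}\mp p^kt).$$
By Lemma \ref{lem_gcd}, the element $\delta Qt$ and the nonzero terms $p^{k'}\mp p^kt$ have weight $o(n)$. Therefore
$$\wt(\delta j)+\wt(-vj)\le\wt(\delta j_0)+\wt(x)-|J|+o(n),$$
and for some outcome the right side is less than $\nu$. We have then written $-vj$ as a nonempty sum of fewer than $2\nu$ powers of $p$, so $j\ne0$. This contradicts the hypothesis.

3) {\em Conclusion.} If $P,Q,r$ are positive integers with $\wt(Pr)>\wt(\delta Qr)$, then $0$ is good whenever the lowest digits of $x$ are those of $Pr$. This contradicts 2).

Now write $Pr=\sum b_\gamma\gamma$, and suppose that $b_{\gamma_0}<0$. For a large square $L$, condition on the event that the $L$ digits of $x$ starting at the position of $\gamma_0$ all equal $p-1$. Its probability tends to $p^{-L}$. Adding $|b_{\gamma_0}|\gamma_0$ to this block lowers its weight by $(p-1)L-O(1)$.

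For each $\gamma$ with $b_\gamma>0$, consider the $\sqrt L$ digits of $x$ just above the digits of $b_\gamma\gamma$. In the independent case of 1), they all vanish with conditional probability tending to $p^{-\sqrt L}$. In the dependent case this probability tends to $0$, because a run of zeros makes a value of $\theta$ small and nonnegative, while a run of digits $p-1$ makes it small and negative. So with probability bounded away from zero, each of these blocks contains a nonzero digit. Subtracting $b_\gamma\gamma$ from that digit costs $O(\sqrt L)$. For large $L$ the position $0$ is then good, which contradicts 2). \done

\begin{proposition}\label{prop_rec}
Suppose that $(x+1)^d-x^d=1$ has at most two solutions in $\F_q$. After multiplying $d$ by an element of $\Gamma$, we have
$$(p-1)(Qd-P)=0,$$
where either $P\in\cO$ and $Q$ is a positive integer, or $P,Q$ are as in (\ref{binom}). Moreover $d_0\notin\Gamma$.
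\end{proposition}
\pf Suppose that $d_0=1$. By Lemma \ref{lem_gcd}, $x^d=x$ on a subgroup of $\F_q^*$ of index $q^{o(1)}$. By the estimate for Jacobi sums, there are more than two $x$ with both $x$ and $x+1$ in this subgroup. This is excluded, so $d_0\notin\Gamma$.

Take $P,Q$ of the first kind if $d_0\in K^*\Gamma$ for some $m$, and as in (\ref{binom}) otherwise. It suffices to show that the order $N$ of $w=Qd-P$ is bounded. For then the order of $p$ modulo $N$ is a bounded divisor of $n$, so $N\mid p-1$.

Suppose that $N\to\infty$. Let $\delta=\gcd(d,q-1)$, and choose a unit $u$ with $du=\delta$. The pairs $(1,d)$ and $(\delta,u)$ both satisfy the first hypothesis of Lemma \ref{lem_move}, and $Pu-\delta Q=-uw$ has order $N$.

1) Let $d_0\in K$. Multiplying by an element of $\cO$ makes the coefficient of $u$ a positive integer and leaves the order unbounded. By Lemma \ref{lem_move} with $r=1$, both $d_0$ and $1/d_0$ have nonnegative coordinates in the basis $1,U,\ldots,U^{m-1}$. Each therefore has a single nonzero coordinate, and we may assume that $d_0$ is a positive rational number.

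Now use the last assertion of the lemma, with $r$ least such that $\delta Qr\ge p^L$. As $L$ grows, $\wt(\delta Qr)$ stays bounded, while $\wt(Pr)$ does so only if $P/(\delta Q)\in\Z[1/p]$. Applied to both pairs, this gives $d_0,1/d_0\in\Z[1/p]$. Hence $d_0\in\Gamma$, a contradiction.

2) Otherwise $d_0$ is not a unit of $\cR\otimes\Q$, so case (b) applies to one of the two pairs. In the notation of the lemma, $Q=1+T'$ and $P$ is $\delta$ or $\delta(1+T)$. Take $r=\sum_{i<R}(-T')^i$ with $R$ large and odd. Then $Qr=1+T'^R$, so $Pr$ is nonnegative. This requires $P=\delta(1+T)$ with $T=p^eT'^j$ for some integers $e,j$. The middle coefficients of $Pr$ are then $(-1)^i\delta(1+(-1)^jp^e)$, so $e=0$ and $j$ is odd. But then $Q$ divides $P$, a contradiction. \done

\begin{definition}
For $C$-rough $n$, an exponent is {\em $C$-algebraic} if it is equivalent to some $d$ with
$$cd\equiv a_0+a_1p^k+\cdots+a_{m-1}p^{(m-1)k}\pmod{q-1},$$
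where $1\le c,m\le C$, $|a_j|\le C$ and $mk\equiv1\pmod n$.
\end{definition}

The number of classes of $C$-algebraic exponents is bounded in terms of $C$ alone.

\begin{theorem}\label{thm_ab}
There is a constant $C$ with the following property. If $n$ is $C$-rough and $x^d$ is almost bent on $\F_{2^n}$, then $d$ is equivalent to $(2^i+1)/(2^j+1)$ for some $i,j\ge0$, or $d$ is $C$-algebraic. In particular there are $O(n^2)$ classes of such exponents.
\end{theorem}
\pf An almost bent monomial satisfies (\ref{V}), is a permutation, and is almost perfect nonlinear \cite{Ca}. If there were a counterexample for every $C$, these would form a sequence contradicting Proposition \ref{prop_rec}. \done

\begin{example}
The Gold and Kasami exponents are equivalent to $(2^i+1)/(2^0+1)$ and $(2^{3j}+1)/(2^j+1)$. The Welch exponent $2^{(n-1)/2}+3$ has the algebraic limit $3+2^{-1/2}$. So both alternatives occur.
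\end{example}

%===========================================================================
\section{The Case of an Algebraic Limit}\label{sec_alg}

Let $p$ be odd. Up to and including Lemma \ref{lem_rat}, the sequence consists of exponents of weakly regular bent functions, and $d_0\in K$. Our aim is to show that $d_0$ has the form (\ref{binom}) up to a factor in $\Gamma$. By Proposition \ref{prop_rec} we may assume that
$$cd=P=\sum_{j=0}^{m-1}a_jU^j,\qquad a_j\in\Z,\quad c\ge1,\quad p\nmid c.$$
Write $U^lP=\sum_ja_{lj}U^j$ for $0\le l<m$. The matrix $(a_{lj})$ is invertible. Its rows are cyclic shifts of $(a_j)$, with some entries multiplied by $p$.

For $\lambda,\mu\in\F_p^*$, let $\mathcal C$ be the curve $\lambda\alpha^c+\mu\beta^c=2$, $\alpha\beta\ne0$. On $\mathcal C^m$ define
$$R_l=\lambda^2\prod_j\alpha_j^{a_{lj}}+\mu^2\prod_j\beta_j^{a_{lj}}-2.$$
The next lemma is the only place where weak regularity is used.

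\begin{lemma}\label{lem_sq}
The product $R_0R_1\cdots R_{m-1}$ is a square in $\overline\F_p(\mathcal C^m)$.
\end{lemma}
\pf Otherwise the cover $X$ given by $s^2=\prod_l(2R_l)\ne0$ is geometrically irreducible. Let $\sigma(v_0,\ldots,v_{m-1})=(v_1,\ldots,v_{m-1},\mathrm{Frob}(v_0))$. Then $R_l\circ\sigma=R_{l+1}$, where $R_m=R_0^p$. So $\sigma$ lifts to $X$ by $s\mapsto(2R_0)^{(p-1)/2}s$. Write $mk=n+b$ with $0\le b<m$, and let $\iota$ change the sign of $s$. By (R4), there is a point with
$$\mathrm{Frob}^k(v,s)=\iota\sigma^b(v,s).$$

Since $\sigma^m=\mathrm{Frob}$ on $\mathcal C^m$, the point $v$ is defined over $\F_q$. Let $U$ act on $\F_q$-points as a power map, so that $U^b=\mathrm{Frob}^k$. As $\gcd(b,m)=1$, the equalities $\sigma^bv=U^bv$ and $\sigma^mv=U^mv$ give $\sigma v=Uv$. Hence $R_0(v)=A^d+B^d-2$, where $A=\lambda\alpha_0^c$ and $B=\mu\beta_0^c$. By Lemma \ref{lem_bent}, $2R_0(v)=t^2$ with $t\in\F_q^*$. Thus $s=\pm\prod_lt^{U^l}\in\F_q$ and $s^U=t^{p-1}s$. It follows that $\sigma^b(v,s)=\mathrm{Frob}^k(v,s)$, which contradicts $s\ne0$. \done

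We shall test this lemma with initial forms. Take $\lambda=1$ and $\mu=-1$, and put $\tau=\alpha/\beta$ and $t=1/\beta$. Then $\tau^c=1+2t^c$, and up to a monomial in the $t_j$,
\begin{equation}\label{Rl}
R_l=1+\prod_j\tau_j^{a_{lj}}-2\prod_jt_j^{a_{lj}}.
\end{equation}
Let $\infty$ be the point $\tau=1$, $t=0$ of the projective curve. Choose a point on each factor, expand the $R_l$ in local parameters, and give these parameters positive weights $v_j$. The product of the initial forms must be a square. Since $p$ is odd, a polynomial with exactly two terms is never a monomial times a square.

\begin{lemma}\label{lem_supp}
All $a_j$ are nonnegative, and at most two of them are nonzero.
\end{lemma}
\pf Suppose that both signs occur. Put all coordinates at $\infty$, and choose generic weights with $\sum a_jv_j=0$. The initial form of $R_0$ has two terms. The others are monomials, because no two rows are proportional. This is impossible. If no $a_j$ is positive, then $z=c$ violates (\ref{V}). So all $a_j\ge0$.

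Suppose that at least three are positive, among them $a_i$ and $a_j$. Put coordinate $i$ at a point with $\alpha=0$, coordinate $j$ at a point with $\beta=0$, and the others at $\infty$. After multiplication by a monomial, the three terms of $R_l$ have weights
$$a_{li}v_i,\qquad a_{lj}v_j,\qquad M_l=\sum_{k\ne i,j}a_{lk}v_k>0.$$
Take generic weights in the hyperplane $a_iv_i=a_jv_j$. Call $l$ {\em tied} if $(a_{li},a_{lj})$ is a positive multiple of $(a_i,a_j)$. If $l$ is tied and $M_l>a_{li}v_i$, then the initial form of $R_l$ is a fixed polynomial with two terms. In all other cases it is a monomial; when $a_{li}=a_{lj}=0$ it is the constant $2$.

For tied $l$, the linear forms $M_l-a_{li}v_i$ are pairwise nonproportional on the hyperplane, and the form for $l=0$ takes both signs. So there are two generic choices of weights at which only this sign differs. The two products of initial forms then differ by a monomial times a polynomial with two terms. They cannot both be squares. \done

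\begin{lemma}\label{lem_twoterms}
If two $a_j$ are nonzero, then $d_0$ is $1+U^j$ or $(1+U^j)/2$ for some $j$, up to a power of $U$.
\end{lemma}
\pf Write $P=U^i(a+bU^j)$, where $a\ge b\ge1$ are prime to $p$ and $m\nmid j$. Extend the variables to all indices by $t_{l+m}=t_l^p$ and $\tau_{l+m}=\tau_l^p$. Up to $p$-th powers and roots, which do not affect parity, the functions (\ref{Rl}) are
$$S_l=1+\tau_l^a\tau_{l+j}^b-2t_l^at_{l+j}^b,\qquad l\bmod m.$$
Put coordinate $0$ at a point where $\tau$ is a primitive $2a$-th root of unity $\zeta$, and put the others at $\infty$. Every $S_l$ other than $S_0$ and $S_{-j}$ is a unit there. If $2a\nmid c$, then $s=\tau_0-\zeta$ is a local parameter and $t_0$ is a unit. If $2a\mid c$, take $s=t_0$. In these two cases, respectively,
$$S_0=c_1s+c_2t_j^c+c_3t_j^b+\cdots,\qquad S_0=c_1s^c+c_2t_j^c+c_3s^at_j^b+\cdots,$$
where $c_1c_2c_3\neq0$ and each omitted monomial is a proper multiple of a displayed one.

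Suppose that $a>b$. Then $S_{-j}$ is a unit too. In the first case, a small weight for $s$ makes the initial form of the product have odd degree in $s$. In the second case $a+b<c$, so for suitable weights the initial form of $S_0$ has two terms. Both are impossible.

So $a=b$, and $S_{-j}$ is obtained from $S_0$ by replacing $t_j$ with $t_{-j}$. Suppose that $c\ne a,2a$. The expansions give a finite nonempty set $E$ of positive numbers with the following property. The initial form of $S_0$ has two terms if the ratio of the weights of $s$ and $t_j$ lies in $E$, and it is a monomial otherwise. Give $t_j$ and $t_{-j}$ different weights $v$ and $v'$; this is automatic if $m\mid2j$. Then $vE\ne v'E$. So for some weight of $s$, exactly one of the two initial forms has two terms. This is impossible. \done

\begin{lemma}\label{lem_rat}
If only one $a_j$ is nonzero, then $d_0$ has the form (\ref{binom}), up to a power of $U$.
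\end{lemma}
\pf We may assume that $m=1$ and $cd=a$, where $a\ne c$ are positive and prime to $p$, and $c$ is least. As $a\equiv2c\pmod{p-1}$, the integer $a$ is even. Write $(a,c)=N(a_0,c_0)$ with $a_0,c_0$ coprime. Then $N$ is the order of $c_0d-a_0$, and $N\mid p-1$. Since $n$ is prime to $p-1$, it is also the order of $2c_0-a_0$ modulo $p-1$. Hence the \'etale maps $(A,y,B,y')=(\lambda\alpha^c,\lambda^2\alpha^a,\mu\beta^c,\mu^2\beta^a)$ together cover the curve
$$A+B=2,\qquad y^c=A^a,\qquad y'^c=B^a,\qquad AB\ne0.$$
By Lemma \ref{lem_sq}, every zero of $R=y+y'-2$ on this curve is multiple.

Put $s=\min(a,c)$ and $e=|a-c|$. The product of $R$ over the $c^2$ branches is a polynomial in $A$. At infinity each branch grows like $A^{a/c}$, except for at most $c$ branches with $y/y'\to-1$, for which the exponent drops by $s/c$. At each of $A=0$ and $A=2$, at most $c$ branches vanish, each to order $s/c$. So $R$ has at least $ac-3s$ zeros, counted with multiplicity.

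At a multiple zero, differentiation gives $y/A=y'/B$. Hence $y=A$, $y'=B$ and $A^e=B^e=1$. Put $\rho=-A/B\ne1$. Replacing $A$ by $A(1+\epsilon)$, we find
$$R=A\sum_{k\ge2}\binom{a/c}{k}(1-\rho^{k-1})\epsilon^k.$$
Let $p^r$ divide $e$ exactly. By Lucas' theorem, the binomial coefficients with $k=p^r$ and $k=p^r+1$ are nonzero. So the multiplicity is at most $p^r+1$. If $M$ is the number of common roots of $X^e-1$ and $(2-X)^e-1$, we obtain
$$s(s+e)-3s\le(p^r+1)M\le(1+p^{-r})e.$$
Thus $s\le2$. If $s=1$, then $c=1$ and (R5) applies. So let $s=2$.

Suppose that $e\ge4$. The inequality gives $r=0$ and $M\ge e-1$. Hence, for some $x_0,x_1$,
$$(X-x_1)(X^e-1)=\pm(X-x_0)((2-X)^e-1).$$
Comparing the coefficients of $(X-2)^j$ gives $2\binom e{j-1}=(x_1-2)\binom ej$ for $2\le j\le e-1$. The ratio $\binom ej/\binom e{j-1}$ is therefore a nonzero constant in $\F_p$. It equals both $(e-1)/2$ and $2/(e-1)$, so it is $\pm1$. The value $1$ would give $e\equiv3$, $p\ne3$ and $\binom e3\equiv e\pmod p$, which is false. The value $-1$ gives $\binom{e+1}j\equiv0$ for $1\le j\le e$. So $e+1=p^k$ and $\{a,c\}=\{2,p^k+1\}$, as required.

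If $e\le3$, then $(a,c)$ is $(4,2)$, $(2,4)$, $(2,5)$ or $(2,3)$. The first two give $d_0=2$ and $d_0=1/2$. The third forces $p=3$, and then $d_0=(1+3)/(1+9)$. The last forces $p=5$. Then $y=12$ has digits $2,2$, and $dy=8$ has weight $4$. This contradicts Lemma \ref{lem_bent}. \done

We can now prove the main theorem.

\begin{theorem}\label{thm_main}
For each odd prime $p$ there is a constant $C$ such that the following holds for every $C$-rough $n$ and every $a\in\F_{p^n}^*$.

1) The function $Tr(ax^d)$ is weakly regular bent if and only if $d$ is equivalent to $p^k+1$ for some $k\ge0$, or $p=3$ and $d$ is equivalent to $(3^k+1)/2$ with $\gcd(k,2n)=1$.

2) Every other $d$ for which $Tr(ax^d)$ is bent, and so every other planar exponent, is $C$-algebraic.
\end{theorem}
\pf The listed functions are weakly regular bent \cite{CM,HK,HHKWX}. Suppose that for every $C$ there is a counterexample to one of the remaining assertions. By Lemma \ref{lem_bent}, Proposition \ref{prop_rec} applies to this sequence. If its first alternative holds, the exponents are $C$-algebraic for a fixed $C$. They are then counterexamples to 1), so Lemmas \ref{lem_supp}--\ref{lem_rat} apply. In either case we may assume that $P,Q$ are as in (\ref{binom}), not both $1$, and that $w=Qd-P$ has bounded order. As before, this order divides $p-1$. Since $n$ is prime to $p-1$, a multiple of $w$ is zero as soon as it is zero modulo $p-1$. Recall that $d\equiv2\pmod{p-1}$.

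If $Q=1$, then $P=1+T$ and $w=0$. So $d=p^k+1$.

Let $Q=1+T'$, where $T'\ne1$ if $p=3$. If $P=1+T$, then $w\equiv2\pmod{p-1}$, and we let $r$ be a sum of $(p-1)/2$ powers of $p$. If $P=1$, we let $r$ be a sum of $p-1$ powers of $p$. In both cases $rw=0$. Choose the powers so that their products with $Q$ have disjoint supports. Then the digits of $y=Qr$ are at most $(p-1)/2$, and $dy=Pr$ has weight at most $p-1$. As $\wt(y)$ is $p-1$ or $2(p-1)$, this contradicts Lemma \ref{lem_bent}.

There remains $p=3$ and $Q=2$. If $P=1$, replace $(P,Q)$ by $(1+1,1+3)$, which has just been excluded. Otherwise $w=0$ and $2d=1+3^k$, where we may take $k$ odd because $n$ is odd. Both $d$ and $(3^k+1)/2$ are even, while $(q-1)/2$ is odd. Hence $d=(3^k+1)/2$ in $\Z_{q-1}$, and planarity gives $\gcd(k,n)=1$ \cite{CM}.

Thus the exponents in the sequence are on the list, a contradiction. \done

\begin{example}
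For every sufficiently large prime $n$, the only non-quadratic weakly regular monomial bent functions over $\F_{3^n}$ are those whose duals are computed in \cite{HZS,HYT}. For each $p\ge5$ and every sufficiently large prime $n$, there are none over $\F_{p^n}$.
\end{example}

%===========================================================================
\section{Concluding Remarks}\label{sec_con}

The digit inequality (\ref{V}) forces an exponent to satisfy a relation of bounded size. In degrees without small prime factors, this leads to a classification of the weakly regular monomial bent functions, and it leaves only a bounded number of undetermined classes of planar exponents.

Three questions remain. The first is whether every planar monomial has weakly regular components. A positive answer would remove the exceptions in part 2) of Theorem \ref{thm_main}. The second concerns degrees with small prime factors, where Theorem \ref{thm_rel} still holds but the ring $\cR$ has zero divisors. The third is to find explicit constants in Theorems \ref{thm_ab} and \ref{thm_main}, which our limiting argument does not provide.

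%===========================================================================
\end{document}
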